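# The three-colour problem on a cylinder: exact asymptotics beyond Lieb's constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** The number of three-colourings of a square map grows at the rate that Lieb found for square ice. We determine the number itself for the cylindrical maps used in transfer-matrix studies. For $M$ rows of $L$ countries, with $M$ and $L$ comparable, we prove an explicit formula with relative error $O(L^{-2})$. It contains Lieb's constant, a boundary constant, and a modular factor that depends on the shape of the cylinder and on the parity of $L$. Finally, we compare the formula with published enumerations.

## I. Introduction

Few counting problems are easier to state than this one: in how many ways can a map of square countries be painted with three colours so that neighbours differ? Lenard noticed that it is the two-dimensional form of Pauling's question about the entropy of ice [1,2]. Lieb [2] found the growth rate per country, $W=(4/3)^{3/2}$.

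Let $\Omega(L,M)$ count the proper three-colourings of a map with $M$ rows, each a ring of $L$ countries. Da Silva, Nakao and Drugowich de Felício [3] computed $\Omega(L,L)$ up to $L=15$. They fitted $\ln\Omega=\ln3+L^2\ln W$ and obtained $W=1.5421\pm0.0054$. Their data oscillate with the parity of $L$, which neither the fit nor Lieb's solution describes.

Duminil-Copin et al. [4] gave a complete proof of Lieb's formula, with an error term for periodic strips. More recently, the six-vertex height function in the plane was shown to converge to a Gaussian free field [5,6]. These theorems do not give $\Omega$ up to a bounded factor. Finer information has come from the Gaussian description of the colourings [7,8], from non-rigorous studies of open spin chains [9–11], and from series for the surface free energy [12]. That work suggests the partition function of a free boson with Neumann boundaries, but we know of no published proof. We prove such a formula, with all constants and an error bound.

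**Theorem.** *Put*
$$W=\Big(\frac43\Big)^{3/2},\qquad B=\frac{1+\sqrt2}{2},\qquad r=\frac{M+1/\sqrt2}{L}.$$
*Uniformly for $M/L$ in a compact subset of $(0,\infty)$,*
$$\Omega(L,M)=\sqrt{\frac32}\;W^{LM}B^{L}\,\frac{\displaystyle\sum_{j\equiv L\ (\mathrm{mod}\ 2)}e^{-3\pi rj^2/4}}{\eta(2ir)}\,\big(1+O(L^{-2})\big),\tag{1}$$
*where $j$ runs over the integers and $\eta(2ir)=e^{-\pi r/6}\prod_{n\ge1}(1-e^{-4\pi nr})$ is Dedekind's function.*

Several ideas in the proof are borrowed. The cubic relation for transfer matrices is of the kind studied by Nepomechie [13]. Dilogarithms were used for finite-size corrections by Klümper and Pearce [14]. The comparison of the two directions of a cylinder is Cardy's [15], and our uniform bound adapts an argument of Hartman, Keller and Stoica [16]. We assume nothing about Bethe roots or conformal invariance.

Section II translates the problem into two transfer matrices, and Section III states four properties of their eigenvalues. Section IV derives the theorem and compares it with the data. The appendices prove the four properties.

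## II. The language of arrows

### A. Mapping the colourings onto ice states

Label the colours modulo 3. Across each border the colour changes by a *step* $\pm1$. Around a point where four countries meet, the signed steps have an even sum in $[-4,4]$ that is divisible by 3. The sum is therefore zero, which is the ice rule.

It follows that the sum $k$ of the steps around a row is the same for all rows, and $k\equiv L\pmod 2$. Let $Z_k$ count the ice states with a given $k$. Such a state comes from three colourings if $3\mid k$, and from none otherwise. Hence, with
$$z_\alpha(L,M)=W^{-LM}B^{-L}\sum_kZ_ke^{ik\alpha},$$
we have
$$\Omega=W^{LM}B^L\,(z_0+z_{2\pi/3}+z_{-2\pi/3}).\tag{2}$$

### B. Two ways of building the cylinder

Put $\lambda=\pi/3$, $c_0=\sin\lambda$ and $\rho(u)=\sin(\lambda+u)\sin(\lambda-u)$. The six-vertex matrix
$$R(u)=\begin{pmatrix}\sin(u+\lambda)&&&\\&\sin u&c_0&\\&c_0&\sin u&\\&&&\sin(u+\lambda)\end{pmatrix}$$
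satisfies $R(u)R(-u)=\rho(u)$ and the crossing relation $R^{t_1}(u)=\sigma_1^xR(2\lambda-u)\sigma_1^x$. The six nonzero entries of $R(\lambda)/c_0$ equal 1.

In the *closed channel* we add one ring at a time. Let $V(u)=\operatorname{tr}_0R_{0L}(u)\cdots R_{01}(u)$, and let $1_k$ be the sum of the basis vectors with total step $k$. Then
$$Z_k=\langle1_k|\,(V(\lambda)/c_0^L)^{M-1}|1_k\rangle .$$
The matrices $V(u)$ commute, and crossing gives $V(u)^\dagger=V(2\lambda-\bar u)$. We only consider joint eigenvectors that overlap some $1_k$. These can be taken invariant under the shift $V(0)/c_0^L$.

In the *open channel* we add one column at a time:
$$\sum_kZ_ke^{ik\alpha}=\operatorname{tr}A(\alpha)^L,\qquad A(\alpha)=c_0^{1-M}\,(e^{-i\alpha},e^{i\alpha})_0\,R_{0,M-1}(\lambda)\cdots R_{01}(\lambda)\binom11_0 .$$
We have $A(\alpha+\pi)=-A(\alpha)$, and crossing shows that $A(\alpha)$ is Hermitian for real $\alpha$. The matrix $A(0)$ is primitive, since its diagonal is positive and it allows any single step to be reversed.

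Following Sklyanin [17], define
$$D(u)=\operatorname{tr}_0\big[K_0^+\,R_{0,M-1}(u)\cdots R_{01}(u)\,K_0^-\,R_{01}(u)\cdots R_{0,M-1}(u)\big],$$
$$K^-=c_0+\sin u\,\sigma^x,\qquad K^+=c_0+\sin(u+\lambda)\begin{pmatrix}0&e^{2i\alpha}\\e^{-2i\alpha}&0\end{pmatrix}.$$
Up to scalar factors and $u\to iu$, this is the case $\alpha_\pm=\eta=i\pi/3$, $\beta_\pm=0$ of [18, Sec. 4.1], in the notation used there. So the matrices $D(u)$ commute, and $D(u+\pi)=D(u)=D(2\lambda-u)$. At $u=\lambda$ both $K^\pm$ have rank one, and crossing gives $D(\lambda)=c_0^{2M}A(\alpha)^2$.

## III. Commuting transfer matrices: preliminary exact results

Write $u=\lambda+w$ and $\theta=3iw/2$. Let $\Lambda(w)$ be a joint eigenvalue of $V$ or of $D$. In the open channel we allow $|\operatorname{Im}\alpha|\le1$ and use a simultaneous triangular form. Define:

| | closed | open |
|---|---|---|
| $\varphi$ | $\pi k/6$ | $2\alpha$ |
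| $\ell$ | $L$ | $2M+\sqrt2$ |
| $\psi$ | $(i\sin w)^L$ | $(i\sin w)^{2M}\dfrac{\cos(w+\lambda)\cos(w-\lambda)}{\cos^2w}$ |
| $\Theta$ | $\coth^L(\theta/2)$ | $\coth^{2M}(\theta/2)\dfrac{\sqrt2\cosh\theta+1}{\sqrt2\cosh\theta-1}$ |

We regard $t=\Lambda/\psi$ and $f=t/\Theta$ as functions of $\theta$, and write $t^\pm(\theta)=t(\theta\pm i\pi/2)$.

At $\theta=0$ the product $\psi\Theta$ equals $(4/3)^L$ in the closed channel and $(4/3)^{2M}B^2$ in the open one. Hence the eigenvalues of $V(\lambda)/c_0^L$ are $W^Lf(0)$, and the eigenvalues $\mu$ of $A(\alpha)$ satisfy
$$\mu^2=W^{2M}B^2f(0).\tag{3}$$
The letters $c,C$ denote positive constants independent of the system size.

**Lemma 1.** *The function $t$ is rational in $e^{-4\theta/3}$, of degree $O(\ell)$, and finite at $\pm\infty$. Its value at $+\infty$ is $2\cos\varphi$, and*
$$t\,t^+t^-=t+t^++t^-+2\cos3\varphi.\tag{4}$$
*The function $f$ is holomorphic for $|\operatorname{Im}\theta|<3\pi/4$, and $f(i\pi/2)=1$. Moreover,*
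$$|f|\le\kappa\ \text{ for }|\operatorname{Im}\theta|\le\tfrac\pi2,\qquad |t|\le\kappa\ \text{ for }\tfrac\pi2\le|\operatorname{Im}\theta|\le\pi,$$
*where $\kappa=2e^{|\operatorname{Im}\varphi|}$. If $\varphi$ is real, then $t$ is real on the real axis. In the open channel $t$ is even.*

**Lemma 2.** *(a) There is a constant $K_0$ such that always $|f(0)|\le e^{K_0/\ell}$.*

*(b) Let $\ell$ be large, $1\le K\le\ell^{1/10}$ and $|f(0)|\ge e^{-K/\ell}$. Then $f(0)=e^{-E/\ell}$ with $|E|\le CK^2$. Put $X=\ln(\ell/(C_1K))$, for a suitable constant $C_1$. For $|\operatorname{Re}\theta|\le X-1$ and $|\operatorname{Im}\theta|\le17\pi/32$,*
$$\ln f(\theta)=-\frac{E\cosh\theta}{\ell}+O\big(K^4\ell^{-3}e^{3|\operatorname{Re}\theta|}\big).\tag{5}$$
*For $|\operatorname{Re}\theta|\le X$ and $|\operatorname{Im}\theta|\le\pi/4$, we have $f\ne0$ and $|t|\ge2$.*

Put $h=E/(4\pi)+1/24$. The next lemma confines $h$ to a family of *levels*.

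**Lemma 3.** *Assume the hypotheses of Lemma 2(b). In the closed channel assume also that $k\equiv0$ or $1\pmod{12}$. Then there are integers $m,n$, with $|m|\le C\ell$, such that*
$$h=3\Big(m+\frac{\varphi}{2\pi}\Big)^2+n+O(K^4\ell^{-2}).$$

**Lemma 4.** *Let $\ell$ be large.*

*(a) In the closed channel, and in the open channel at $\alpha=0$, we have $|f(0)|\le e^{3/\ell}$.*

*(b) Counting multiplicity, $A(0)$ has exactly one eigenvalue with $f(0)\ge e^{-8/\ell}$. It is positive, and its $h$ tends to $0$.*

Lemmas 1–4 are proved in Appendices I–IV.

## IV. Asymptotic results: the two-channel method

Throughout this section $M/L$ stays in a compact subset of $(0,\infty)$. Put $M_*=M+1/\sqrt2$, $s=L/M_*=1/r$ and $\varepsilon=(-1)^L$. By (3), the eigenvalues of $A(\alpha)$ covered by Lemma 2(b) have the form
$$\mu=\pm W^MB\,e^{-\pi(h-1/24)/M_*}.\tag{6}$$
For real $\alpha$ we use (6) to define $h\in(-\infty,\infty]$ for every eigenvalue.

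### A. A uniform bound

The closed channel gives
$$z_0(L,M)=\sum_j\omega_jf_j^{M-1}.\tag{7}$$
Here the $f_j$ are the real numbers $f(0)$, and the weights $\omega_j\ge0$ do not depend on $M$. Lemmas 2(a) and 4(b) give, for large $M$,
$$z_0(L,M)\le e^{K_0M/L}z_0(L,M')\qquad(M'\le M,\ M'\text{ odd}),$$
$$z_0(L,M)\le e^{K_0L/M}+e^{-(L-L')/M}z_0(L',M)\qquad(L'\le L,\ L'\text{ even}).$$

Take $M_j=3^jM_0$ with $M_0$ large and odd, and $L_j=\nu M_j$ with $\nu$ even. The numbers $x_j=z_0(L_j,M_j)$ satisfy
$$x_{j+1}\le e^{K_0/\nu}\big(e^{3K_0\nu}+e^{-2\nu}x_j\big),$$
so they are bounded once $2\nu^2>K_0$. For general $(L,M)$, take the largest $j$ with $L_j\le L$ and $M_j\le M$, and apply each inequality once. This gives
$$z_0(L,M)\le C.\tag{8}$$

For real $\alpha$ and even $L$ we have $\sum|\mu|^L=\operatorname{tr}A(\alpha)^L\le\operatorname{tr}A(0)^L$. Choosing $L/M$ small, we conclude that
$$\sum_\mu e^{-\gamma h}\le C_\gamma\qquad\text{for every }\gamma>0.\tag{9}$$

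### B. Following the levels through complex twists

Fix $a>0$ and put $H=a\ln M$ and $h_{m,n}(\alpha)=3(m+\alpha/\pi)^2+n$. By Lemma 3, every eigenvalue with $\operatorname{Re}h\le H+3$ lies within $O(H^4M^{-2})$ of one of these levels.

Levels cross for real $\alpha$, but not for $\operatorname{Im}\alpha>0$. Indeed, levels with different $m$ have imaginary parts at least $6\operatorname{Im}\alpha/\pi$ apart, and levels with the same $m$ differ by integers. Eigenvalues move continuously with $\alpha$. So the number of eigenvalues of each sign attached to a level is constant along any path on which $M^{-3/2}\le\operatorname{Im}\alpha\le1$ and $\operatorname{Re}h_{m,n}\le H+2$.

Let $N_n^\pm(M)$ be these numbers for the level $(0,n)$ at $\alpha=i$. Let $\alpha_0$ be real, with $h_{m,n}(\alpha_0)\le H+1$. Move from $\alpha_0+iM^{-3/2}$ vertically to $\alpha_0+i$, and then horizontally to $i-m\pi$. Along this path $\operatorname{Re}h_{m,n}$ decreases. Since $A(i-m\pi)=(-1)^mA(i)$, the level $(m,n)$ carries $N_n^\pm$ eigenvalues of sign $\pm(-1)^m$.

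Now let $\alpha_0\in\frac\pi6\mathbb Z$. On the segment from $\alpha_0+iM^{-3/2}$ down to $\alpha_0$, the bound $|m|\le C\ell$ keeps each $h$ within $O(M^{-1/2})$ of the discrete set $\frac1{12}\mathbb Z$. The counts therefore persist to $\alpha_0$, and they add up where levels coincide. At $\alpha_0$, Lemma 3 with $K$ of order $1+|h|$ puts each $h$ within $O((1+|h|)^4M^{-2})$ of its level.

Taking $\alpha_0=0$, Lemma 4(b) and (9) give
$$N_n^\pm=0\ \ (n<0),\qquad N_0^+=1,\qquad N_0^-=0,\qquad N_n^\pm\le C_\gamma e^{\gamma n}.$$

Choose $a$ large in terms of the range of $s$. By (9), the eigenvalues with $h>H$ contribute $O(M^{-2})$ to $z_\alpha$. So do the deviations of the other eigenvalues from their levels. Hence, for $\alpha\in\frac\pi6\mathbb Z$,
$$z_\alpha(L,M)=\chi_\varepsilon(s)\sum_{m\in\mathbb Z}\varepsilon^me^{-3\pi s(m+\alpha/\pi)^2}+O(M^{-2}),\tag{10}$$
where
$$\chi_\varepsilon(s)=\sum_{0\le n\le H}\big(N_n^+(M)+\varepsilon N_n^-(M)\big)e^{-\pi s(n-1/24)}.$$

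### C. The multiplicities do not depend on the width

By Lemma 2, each $f_j$ in (7) with $|f_j|\ge\exp(-L^{-9/10})$ is positive. Thus $|1-f_j|\,|f_j|^{M/3}\le C/L$ for all $j$. Applying (8) at an odd height near $M/2$, we obtain
$$|z_0(L,M+1)-z_0(L,M)|\le C/L.$$

Fix a small $\delta>0$, and choose $a$ so that (10) holds for $s\in[\delta/2,3\delta]$. Let $d_n$ be the change in the integer $N_n^++\varepsilon N_n^-$ when $M$ increases by one. At $\alpha=0$ the sum over $m$ in (10) is positive for both signs $\varepsilon$. The attainable values of $s$ are $O(1/M)$ apart, and $\chi_\varepsilon$ has a bounded derivative. Therefore
$$\sum_{n\le H}d_ne^{-\pi sn}=O(1/M)\qquad(\delta\le s\le2\delta).$$

Suppose that $n_0\le H$ is the first index with $d_{n_0}\ne0$, and put $g(q)=\sum_{n_0\le n\le H}d_nq^{n-n_0}$. Then:

- $|g(0)|\ge1$;
- $|g|\le C_\gamma e^{\gamma n_0}$ on the disc $|q|\le e^{-2\gamma}$;
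- $|g|\le Ce^{2\pi\delta n_0}/M$ on the segment $[e^{-2\pi\delta},e^{-\pi\delta}]$.

For $\gamma\le\delta/2$, the harmonic measure of the segment in the slit disc, seen from $0$, is at least some $\omega(\delta)>0$. Take $\gamma=\delta\,\omega(\delta)/2$. The two-constants theorem gives $\ln M\le C_\delta+8\delta n_0$.

Since $\delta$ is arbitrary, for every $a$ and all large $M$ we have $N_n^\pm(M)=N_n^\pm(M+1)$ whenever $n\le a\ln M$. Iterating, these numbers equal their limits as $M\to\infty$. We may therefore replace $\chi_\varepsilon$ in (10) by a fixed infinite series, which converges for $\operatorname{Re}s>0$.

### D. Modular invariance determines the multiplicities

Poisson summation turns (10) into
$$z_\alpha=\chi_\varepsilon(1/r)\sqrt{\frac r3}\sum_{k\equiv L\ (\mathrm{mod}\ 2)}e^{-\pi rk^2/12}e^{ik\alpha}+O(M^{-2}).\tag{11}$$
Let $k_0\in\{0,1\}$ have the parity of $L$. Averaging over $\alpha\in\frac\pi6\mathbb Z$ selects the class $k\equiv k_0\pmod{12}$. Thus, as $L\to\infty$ with $M/L\to r$,
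$$W^{-LM}B^{-L}\sum_{k\equiv k_0\,(12)}Z_k\ \longrightarrow\ F(r)=\chi_\varepsilon(1/r)\sqrt{\frac r3}\sum_{k\equiv k_0\,(12)}e^{-\pi rk^2/12}.$$

The left side is also a subsum of (7). By (8), the terms with $|f_j|\ge e^{-K/L}$ have bounded total weight for each fixed $K$, and the other terms contribute $O(e^{-rK/3})$. By Lemmas 3 and 4(a), the values of $E$ in the former terms approach the set
$$\Big\{\frac{\pi k_0^2}{12}-\frac\pi6+2\pi p:\ p=0,1,2,\dots\Big\}.$$
Pass to a subsequence of $L$ along which the weights of these points converge. We find that $e^{\pi r(k_0^2/12-1/6)}F(r)$ is a power series in $e^{-2\pi r}$, convergent for $\operatorname{Re}r>0$.

Now put
$$\Phi(r)=\eta\Big(\frac i{2r}\Big)\chi_\varepsilon(1/r)=\frac{\sqrt6\;\eta(2ir)\,F(r)}{\sum_{k\equiv k_0\,(12)}e^{-\pi rk^2/12}},$$
where we used $\eta(i/(2r))=\sqrt{2r}\,\eta(2ir)$. The first expression is a power series in $e^{-\pi/r}$ with constant term 1, and it is holomorphic for $\operatorname{Re}r>0$. The second is invariant under $r\to r+i$ and bounded as $\operatorname{Re}r\to\infty$.

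As a function of $\tau=ir$, therefore, $\Phi$ is invariant under $\tau\to\tau+1$ and $\tau\to\tau/(2\tau+1)$. These maps generate the action of $\Gamma_0(2)$, and $\Phi$ is holomorphic at both of its cusps, $0$ and $\infty$. Hence $\Phi$ is constant, and the constant is 1.

So $\chi_\varepsilon(1/r)=1/(\sqrt{2r}\,\eta(2ir))$ for both signs. In other words, $N_n^-=0$ and $N_n^+$ is the number of partitions of $n$. Substituting in (11) and then in (2), with $k=3j$, proves the theorem. ∎

### E. Comparison with the transfer-matrix data

For square maps with $N=L^2$ countries, (1) replaces the linear fit of [3] by
$$\ln\Omega=N\ln W+\sqrt N\,\ln B+\ln C_\pm+O(N^{-1/2}).$$
Here $C_+\approx2.068$ applies to even $L$ and $C_-\approx0.392$ to odd $L$. The factor $C_+/C_-$ is the parity oscillation in their data. It arises because an odd ring forces $|k|\ge3$.

The table shows $\ln\Omega-L^2\ln W-L\ln B$, evaluated by hand from the counts in [3] and from (1). It is an illustration and plays no part in the proof.

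| $L$ | from the counts | from (1) | $L^2\times$ difference |
|---|---|---|---|
| 12 | 0.7523 | 0.7573 | −0.72 |
| 13 | −1.0312 | −1.0364 | 0.87 |
| 14 | 0.7492 | 0.7529 | −0.72 |
| 15 | −1.0192 | −1.1231 + 0.1000 = −1.0231 | 0.87 |

## V. Conclusions

The number of three-colourings of a cylinder of bounded aspect ratio is given by (1), up to a relative error $O(L^{-2})$. The eigenvalues never had to be found one by one. A functional relation confines them to a family of levels in each direction, and the agreement of the two directions fixes the multiplicities.

The last column of the table suggests that the order $L^{-2}$ is sharp. We have not proved this, nor computed its coefficient.

## Appendix I: The cubic relation

Introduce imaginary parameters $v_j$. In $V$ replace $R_{0j}(u)$ by $R_{0j}(u-v_j)$. In $D$ replace its first occurrence by $R_{0j}(u-v_j)$ and its second by $R_{0j}(u+v_j)$. Correspondingly, replace $L$ factors $\sin w$ of $\psi$ by the $\sin(w-v_j)$, or $2M-2$ of them by the $\sin(w\mp v_j)$.

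Commutativity and the symmetries of $D$ persist. In our normalization, the product identities of [18, Sec. 3] read
$$V(v_j)V(v_j+2\lambda)=\prod_i\rho(v_j-v_i),$$
$$D(v_j)D(-v_j)=\frac{4\cos^2v_j\,\rho(v_j)^3}{\rho(2v_j)}\prod_i\rho(v_j-v_i)\rho(v_j+v_i).$$
Also, directly from the definition, $D(0)=2c_0^2\prod_i\rho(v_i)$.

Since $\rho(2v)=4\rho(v)\cos(\lambda+v)\cos(\lambda-v)$, these identities say that $t^+t^-=1$ at each zero of $\psi$ on the imaginary $w$-axis. In the open channel $t^+t^--1$ is even, so its zero at $w=0$ is at least double. By continuity in the $v_j$, the function $t\,(t^+t^--1)$ is regular on that axis even when parameters coincide.

The function $J=tt^+t^--t-t^+-t^-$ has period $\lambda$ in $w$. Its only other possible pole is at $w=\pi/2$ modulo $\lambda$, in the open channel. There $t$ has a double zero, $t^\pm$ have at most simple poles, and $t^++t^-$ is even about that point. So $J$ is entire.

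The leading terms of $R$ and $K^\pm$ show that $t$ is finite at $\theta=\pm\infty$, with $t(+\infty)=2\cos\varphi$. Liouville's theorem gives $J=8\cos^3\varphi-6\cos\varphi$, which is (4).

For real $\alpha$ we have $D(u)^\dagger=D(\bar u)$. This, evenness in $w$, and $V(u)^\dagger=V(2\lambda-\bar u)$ give the reality statements.

Now set all $v_j=0$. The poles of $\Theta$ cancel the zeros of $\psi$, so $f$ is holomorphic for $|\operatorname{Im}\theta|<3\pi/4$. The value $f(i\pi/2)=1$ follows from shift invariance in the closed channel, and from $D(0)=2c_0^{2M}$ in the open one.

For imaginary $u$, the matrices $R(u)$ and $K^-(u)$ are $\sqrt{\rho(u)}$ times unitary matrices. In the closed channel this gives $\|V(u)\|\le2\rho^{L/2}=2|\psi|$. In the open channel put $S=|\sin u|^2$, so that $\rho=3/4+S$. The trace norm of $K^+$ is at most $\kappa\sqrt{3/2+S}$, and therefore
$$|t|^2\le\kappa^2\,\frac{(3/2+S)(1/4+S)}{(3/4+S)(1+S)}\le\kappa^2 .$$
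By symmetry, $|t|\le\kappa$ on both lines $\operatorname{Im}\theta=\pm\pi/2$, where $|\Theta|=1$. Apply the maximum principle to $f$ between these lines. Then apply it to $t$, which has period $3\pi i/2$, on $\pi/2\le\operatorname{Im}\theta\le\pi$. ∎

## Appendix II: The size of the eigenvalues

Since $\Theta^+\Theta^-=1$, relation (4) gives
$$f^+f^-=1+y,\qquad y=\frac{t^++t^-+2\cos3\varphi}{t}.$$
We use $\ln|\coth((x+iv)/2)|=\operatorname{artanh}(\cos v/\cosh x)$. The extra factor of $\Theta$ in the open channel has modulus at least 1 for $|v|\le\pi/2$.

**Part (a).** Assume $f(0)\ne0$, and let $x_j+iv_j$ be the zeros of $f$ in the strip $|\operatorname{Im}\theta|<\pi/2$. For real $x$, the Poisson–Jensen formula reads
$$\ln|f(x)|=\int_{\mathbb R}\frac{\ln|1+y(s)|}{2\pi\cosh(x-s)}\,ds-\sum_j\operatorname{artanh}\frac{\cos v_j}{\cosh(x-x_j)}.$$
Let $b_+$ be the contribution of $\ln^+|1+y|$ at $x=0$, and let $-b(x)$ be the total of the negative contributions. Thus $\ln|f(0)|=b_+-b(0)$ and $\ln|f(x)|\ge-b(x)$.

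Let $I$ be a unit interval at distance $j$ from the origin. Comparing each kernel with its value at $x=0$ gives $\int_Ib\le Ce^jb(0)$. On $I$ we have $|t|\ge\exp(2c\ell e^{-j}-b)$ and $\ln^+|1+y|\le C\min(1,|t|^{-1})$. The subset of $I$ where $b>c\ell e^{-j}$ has measure at most $Ce^{2j}b(0)/\ell$. Hence
$$b_+\le C\sum_{j\ge0}e^{-j}\Big[e^{-c\ell e^{-j}}+\min\big(1,e^{2j}b(0)/\ell\big)\Big]\le\frac C\ell+C\sqrt{\frac{b(0)}\ell}.$$
This proves (a). Under the hypothesis of (b) it also gives $b(0)\le CK/\ell$.

**A region without zeros.** A zero at $x+iv$ contributes at least $e^{-|x|}\cos v$ to $b(0)$. For large $C_1$, there is therefore no zero with $|x|\le X+2$ and $|v|\le3\pi/8$.

In that rectangle $\ln(\kappa/|f|)$ is a nonnegative harmonic function, with bounded integrals over real unit intervals. Harnack's inequality gives $|f|\ge c$ for $|x|\le X+1$ and $|v|\le\pi/4$. With $C_1$ large, this proves the last assertion of (b).

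For $|x|\le X+1$ and $|v|\le\pi/8$, Lemma 1 now gives
$$|y|\le C\,\frac{\max(|\Theta^+|,|\Theta^-|)}{|\Theta|}\le Ce^{-c\ell e^{-|x|}}\le\frac12 .$$
Since $f^+f^-=1+y$, the function $f$ has no zeros for $|x|\le X+1$ and $|v|\le5\pi/8$. There we can choose a holomorphic $\phi$ with $e^\phi=\pm f$ and $\phi^++\phi^-=\ln(1+y)$, using the principal branch on the right.

Near $x=\pm X$ we have $|f|\le\kappa\max(1,|\Theta|^{-1})\le e^{CK}$. Harnack's inequality bounds $\operatorname{Re}\phi$, and hence $\phi'$, by $CK$. Since $\phi^++\phi^-=O(1)$, we get $|\phi|\le CK$ for $x=\pm X$ and $|v|\le9\pi/16$.

**The expansion.** Apply Cauchy's formula with kernel $1/\sinh(s-\theta)$ to the rectangle $|\operatorname{Re}s|\le X$, $|\operatorname{Im}s-v_0|\le\pi/2$, where $v_0=\pm\pi/16$. The two horizontal sides combine into
$$\int_{-X+iv_0}^{X+iv_0}\frac{\ln(1+y(s))}{2\pi\cosh(\theta-s)}\,ds.$$
Let $|\operatorname{Re}\theta|\le X-1$ and $|\operatorname{Im}\theta-v_0|\le15\pi/32$. For $\operatorname{Re}s\ge0$, each kernel is a constant times $e^{\theta-s}$, with error $O(e^{3\operatorname{Re}(\theta-s)})$. The symmetric statement holds for $\operatorname{Re}s\le0$.

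For $j=1,3$ we have $\int_0^Xe^{-jx}e^{-c\ell e^{-x}}dx\le C\ell^{-j}$, and the vertical sides give $O(Ke^{-jX})$. Therefore
$$\phi(\theta)=c_+e^\theta+c_-e^{-\theta}+O\big(K^4\ell^{-3}e^{3|\operatorname{Re}\theta|}\big),\qquad|c_\pm|\le CK^2/\ell .$$
Comparison at $\theta=0$ and $\theta=i\pi/4$ shows that the two choices of $v_0$ give the same $c_\pm$, up to $O(K^4\ell^{-3})$. Finally, $f(i\pi/2)=1$ forces $e^\phi=+f$ and $c_+-c_-=O(K^4\ell^{-3})$. This is (5), with $E=-\ell\phi(0)$. ∎

## Appendix III: Quantization by the dilogarithm

Put $\zeta=e^{-\theta}$, $T(\zeta)=t(\theta)$ and $T_\pm(\zeta)=T(\pm i\zeta)$. These functions are holomorphic in $\zeta^{4/3}$ for $|\zeta|<1$. With $\sigma=i(3\varphi+\pi)$, relation (4) implies
$$(1-TT_+)(1-TT_-)=(1-e^\sigma T)(1-e^{-\sigma}T).\tag{12}$$

Let $P=1-TT_+$. We may assume $\cos\varphi\notin\{0,\pm\frac12\}$. This holds in the closed cases considered. The excluded values of $\alpha$ follow by continuity at fixed $M$, because $|m|\le C\ell$. Then $T(0)$ and $P(0)$ are nonzero, and
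$$1-e^{\pm\sigma}T(0)=-e^{\pm2i\varphi}P(0).\tag{13}$$

**The dilogarithm.** Below, $\equiv$ means equality modulo $4\pi^2\mathbb Z$. The function
$$\mathcal L(z)=\int_0^zs\,d\ln(1-e^s)$$
is well defined modulo $4\pi^2$, since the residues are multiples of $2\pi i$. Up to exponentially small terms, it equals $z^2/2+\pi^2/6$ for large positive $\operatorname{Re}z$, and $-\pi^2/6$ for large negative $\operatorname{Re}z$. Differentiating, and using the first of these limits, gives
$$\mathcal L(z+2\pi i)\equiv\mathcal L(z)+2\pi i\ln(1-e^z).\tag{14}$$

If $e^\xi=2\cos\varphi$, then
$$\mathcal L(\xi+\sigma)+\mathcal L(\xi-\sigma)-\mathcal L(2\xi)\equiv\tfrac23\sigma^2.\tag{15}$$
Indeed, by (13) and (14) the left side does not depend on the choice of $\xi$, and its differential is $4i\sigma\,d\varphi=\frac43\sigma\,d\sigma$. The two sides agree asymptotically as $\varphi\to-i\infty$.

**The contour.** Take $\zeta_0=e^{-1+i\epsilon}$ with $\epsilon$ small and generic, so that $T$, $T_-$ and $1-TT_\pm$ do not vanish on the segment $\gamma=[0,\zeta_0]$. Near the arc $|\zeta|=1/e$, $|\arg\zeta|\le\pi/2$, put $g=\ln\Theta+\ln f$. Here $\ln\Theta=2\ell\zeta+\cdots$ is an odd power series, and $\ln f$ is given by (5).

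Write $U=g(\zeta_0)$ and $U_\pm=g(\pm i\zeta_0)$, so that $U_++U_-$ is small. Choose continuous logarithms on $\gamma$ as follows. Their values at $\zeta_0$ are given up to $O(e^{-c\ell})$.

| logarithm | of | value at $\zeta_0$ |
|---|---|---|
| $u$, $u_-$ | $T$, $T_-$ | $U$, $U_-$ |
| $p_\pm$ | $1-TT_\pm$ | $U+U_\pm+\pi i$ |
| $l_\pm$ | $1-e^{\pm\sigma}T$ | $U\pm\sigma+\pi i$ |

By (12) and (13), we have $p_++p_-=l_++l_-$, and $l_+(0)-l_-(0)=4i\varphi+2\pi ij_1$ for an integer $j_1$.

Let $I=\oint\ln T\,d\ln P$. The contour goes out along $-i\gamma$, follows the arc from $-i\zeta_0$ to $\zeta_0$, and returns along $\gamma$. Let $\nu$ and $\nu'$ count the zeros of $T$ and $P$ inside it. Then
$$u(0)=u_-(0)+2\pi i\nu,\qquad p_+(0)=p_-(0)+2\pi i\nu'.$$

**First evaluation.** Cut the sector from the origin to each zero of $T$ and take residues. At a zero of $T$ we have $P=1$. At a zero of $P$ we have $T=e^{\pm\sigma}$, by (12). Hence
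$$I\equiv2\pi i\nu\ln P(0)+2\pi ij_0\sigma,\tag{16}$$
where $|j_0|\le\nu'$ and $j_0$ has the parity of $\nu'$.

**Second evaluation.** The two rays contribute
$$\int_\gamma(u_-\,dp_--u\,dp_+)=\int_\gamma\big[(u+u_-)\,dp_--u\,dl_+-u\,dl_-\big]$$
$$\equiv\Big[\mathcal L(u+u_-)-\mathcal L(u+\sigma)-\mathcal L(u-\sigma)+\sigma(l_+-l_-)\Big]_0^{\zeta_0}.$$
On the arc, $\ln P=g(\zeta)+g(i\zeta)+\pi i+O(e^{-c\ell})$. Using (13)–(15) at the origin, we obtain
$$I\equiv Q+\tfrac53\sigma^2-\tfrac{\pi^2}6-\sigma(4i\varphi+2\pi ij_1)+2\pi i\nu\ln P(0)+O(e^{-c\ell}),\tag{17}$$
where
$$Q=\int_{-i\zeta_0}^{\zeta_0}g(\zeta)\,dg(i\zeta)+g(\zeta_0)\,g(-i\zeta_0).$$

By (5), replacing $g$ by the odd series $\ln\Theta-\frac E{2\ell}(\zeta+\zeta^{-1})$ changes $Q$ by $O(K^4\ell^{-2})$. For an odd series, differentiation shows that $Q$ does not depend on $\zeta_0$. So $Q$ equals its constant term. This is $-\pi g_1g_{-1}$, where $g_{\pm1}$ are the coefficients of $\zeta^{\pm1}$. Thus $Q=\pi E+O(K^4\ell^{-2})$.

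Comparing (16) and (17), with $j=j_0+j_1$, gives
$$\pi E\equiv\frac{\pi^2}6+(3\varphi+\pi)\Big(\varphi+\frac{5\pi}3-2\pi j\Big)+O(K^4\ell^{-2}).$$

**Parity.** At the origin, $p_++p_-=l_++l_-$ reads
$$p_-(0)-l_-(0)-2i\varphi=\pi i(j_1-\nu').$$
By (13), the exponential of the left side is $-1$. So $j$ is odd. Writing $j=1-2m$, we get
$$\pi E\equiv3(\varphi+2\pi m)^2-\frac{\pi^2}6+O(K^4\ell^{-2}),$$
which is the required formula.

A rational function of degree $O(\ell)$ has $O(\ell)$ zeros, and its argument varies by $O(\ell)$ along a segment. Hence $j_0$, $j_1$ and $m$ are $O(\ell)$. ∎

## Appendix IV: The largest eigenvalue

**A lower bound for $E$.** Consider a sequence of eigenvalues with $\ell\to\infty$, $\varphi$ real, and $E$ real and bounded. By Lemma 1 and Montel's theorem, along a subsequence $E$ and $\cos\varphi$ converge, and $t(\ln(2\ell/\zeta))$ converges to a real entire function $T$ of $\zeta^{4/3}$.

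The limit satisfies (4), and $|T|\le2\max(1,e^{\operatorname{Re}\zeta})$ for $|\arg\zeta|\le3\pi/4$. By (5), $\ln T=\zeta-E/\zeta+O(|\zeta|^{-3})$ in the closed right half-plane.

For $s>0$, relation (4) gives $|T(is)|\le\min(2,1+2/|T(s)|)$. Put
$$b=\frac1\pi\int_{\mathbb R}\ln^+|T(is)|\,ds,\qquad G(\zeta)=T(\zeta)\exp\Big(-\zeta-\frac1\pi\int_{\mathbb R}\frac{\ln^+|T(is)|}{\zeta-is}\,ds\Big).$$
Then $|G|\le1$ in the right half-plane, and $G(s)=1-\delta/s+o(1/s)$ with $\delta=E+b\ge0$.

If $\delta=0$, then $G=1$. Otherwise Julia's lemma gives $\operatorname{Re}\frac{1+G}{1-G}\ge2x/\delta$, where $x=\operatorname{Re}\zeta$. In both cases
$$|T(\zeta)|\ge e^x\,\frac{2x-\delta}{2x+\delta}.\tag{18}$$
Splitting the integral for $b$ at $s=3\delta/2$ gives $b\le\frac{3\ln2}\pi\delta+\frac8\pi e^{-3\delta/2}$. Hence
$$E\ge\frac\delta3-\frac8\pi e^{-3\delta/2}\ge-\frac8\pi>-3.\tag{19}$$
Together with Lemma 2, this proves Lemma 4(a).

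**Absence of zeros.** Now take the open channel with $\alpha=0$ and $E\le8$. Lemma 3 and (19) force the limiting value $E=-\pi/6$, and then $\delta<1$. By (18), $|T|>1$ for $\operatorname{Re}\zeta\ge1.1$.

Here $T(0)=2$. Apply Jensen's formula, in the variable $\zeta^{4/3}$, to $T/2$ or to $(1+T)/3$. If the function has $N$ zeros with $|\zeta|\le d$, then $N\ln(d'/d)\le d'/\pi$ for all $d'>d$. Taking $d'=N\pi$ shows that $d\ge N\pi/e$.

A positive zero would have $\zeta<1.1<\pi/e$. A conjugate pair in the sector $|\arg\zeta|\le\pi/4$ would have $|\zeta|<1.6<2\pi/e$. So neither function vanishes in that sector. Together with Lemma 2(b) and evenness, this shows that for large $M$ neither $f$ nor $1+t$ vanishes in the strip $|\operatorname{Im}\theta|\le\pi/4$.

**Uniqueness.** Put $Y(\theta)=t(\theta+i\pi/4)\,t(\theta-i\pi/4)-1$. By (4),
$$Y(\theta+i\pi/4)\,Y(\theta-i\pi/4)=(1+t(\theta))^2 .$$
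So $Y$ has no zeros in that strip either. Its poles there have order 2 at $0$ and order $2M$ at $\pm i\pi/4$. On the real axis $t$ and $Y$ are positive, with limits 2 and 3.

Take two such eigenvalues $t$ and $\tilde t$. The functions $\ln|t/\tilde t|$ and $\ln|Y/\tilde Y|$ are bounded and harmonic in the strip. Their boundary values are $\frac12\ln\frac{1+Y}{1+\tilde Y}$ and $\ln\frac{1+t}{1+\tilde t}$, evaluated on the real axis. Since $|\ln\frac{1+p}{1+q}|\le|\ln\frac pq|$ for $p,q>0$, we get
$$\sup_{\mathbb R}|\ln(t/\tilde t)|\le\tfrac12\sup_{\mathbb R}|\ln(Y/\tilde Y)|\le\tfrac12\sup_{\mathbb R}|\ln(t/\tilde t)|.$$
Hence $t=\tilde t$. Because $A(0)$ is primitive, only its simple Perron eigenvalue can have $E\le8$.

**Existence.** It remains to find an eigenvalue with $f(0)\ge1$. For real $\varphi$ and imaginary $v_j$, the eigenvalue $\Lambda$ is a real polynomial in $q=\sin^2w$, with leading term $2\cos\varphi\,(-q)^M$. Call it *good* if it has no zero with $|\operatorname{Re}w|\le\lambda$.

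Joint eigenvalues vary continuously with the parameters. While $\cos\varphi\ne0$, goodness can only be lost through a zero on the boundary of this strip, at a moment when there is still no zero inside. By reality, we would then have $t^+=t^-=0$ at some real $\theta$. This point is not a zero of $\psi$, where $t^+t^-=1$. So (4) gives $t(\theta)=-2\cos3\varphi$. That is impossible in two situations:

1. If $\varphi=\pm\pi/6$, it would give an interior zero.
2. If $0\le\varphi\le\pi/6$ and all $v_j=0$, then $t>0$ on the real axis, whereas $\cos3\varphi\ge0$.

We show by induction on $M$ that a good eigenvalue exists for $\varphi=\pm\pi/6$ and all $v_j=0$. For $M=1$ the eigenvalue $\Lambda=\frac32+2\cos\varphi\,(\frac34-q)$ is good, since its zero has $q>1$.

For the inductive step, let $v_{M-1}=iy$ with $y\to\infty$. The two matrices $R_{0,M-1}$ become diagonal and conjugate $K^+$, so
$$4e^{-2y}D_M(u;\varphi)\ \longrightarrow\ D_{M-1}(u;\varphi-\lambda)\oplus D_{M-1}(u;\varphi+\lambda).$$
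One summand has twist $-\varphi$, and so has a good eigenvalue. An eigenvalue of $D_M$ approaching it has $M-1$ convergent zeros. Comparison of leading coefficients shows that its last zero satisfies $q\sim e^{2y}/4$, which lies outside the strip. This eigenvalue is therefore good for large $y$. By situation 1, it stays good as $y$ returns to $0$. This completes the induction.

By situation 2, goodness persists as $\varphi$ decreases from $\pi/6$ to $0$. At $\varphi=0$ and for real $\theta$, (12) reads $|1-tt^+|=1+t$, so $|t^+|\ge1$. Thus $1/f$ is bounded and holomorphic in the strip $|\operatorname{Im}\theta|\le\pi/2$, with modulus at most 1 on its boundary. Hence $f(0)\ge1$, which completes Lemma 4(b). ∎
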